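# The three positivity conjectures for motivic Chern classes of Schubert cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fehér, Rimányi and Weber made three conjectures about the Schubert expansion of the motivic Chern class of a Schubert cell: sign alternation, log-concavity, and positivity in shifted variables. The first is also the Positivity Conjecture of Aluffi, Mihalcea, Schürmann and Su. We prove the third conjecture, equivariantly and for every flag variety $G/P$. We disprove the other two, even non-equivariantly.

## 1. Introduction

Let $G$ be a simply connected complex semisimple group with maximal torus and Borel subgroup $T\subset B$, simple roots $\alpha_1,\dots,\alpha_r$, and Weyl group $W$. Let $P\supset B$ be parabolic, with minimal coset representatives $W^P$. The equivariant motivic Chern class [BSY, FRW, AMSS2] of the cell $X_P(w)^\circ=BwP/P$ has an expansion
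$$MC_y(X_P(w)^\circ)=\sum_{u\in W^P}c^P(w;u)\,[\mathcal O_{X_P(u)}],\qquad c^P(w;u)\in R(T)[y].$$
We omit $P$ when $P=B$. Put
$$q=-y,\qquad a_i=e^{-\alpha_i},\qquad C(w;u)=(-1)^{\ell(w)-\ell(u)}c(w;u).$$
Let $\overline C(w;u)\in\mathbb Z[y]$ be the non-equivariant specialization of $C(w;u)$, and write $\mathbb N=\mathbb Z_{\ge0}$. The three conjectures are:

- **(I) Signs** ([FRW, §6.1] in type A; [AMSS2, Conjecture 1] in all types). $C(w;u)\in\mathbb N[y,a_1,\dots,a_r]$. In particular $\overline C(w;u)\in\mathbb N[y]$.
- **(II) Log-concavity** ([FRW, Conjecture 6.3]; see also [AMSS3, Conjecture 6]). In type A, the coefficients of $\overline C(w;u)$ form a strictly log-concave sequence.
- **(III) Positivity in new variables** ([FRW, §6.3]). In type A, $(-1)^{\ell(u)}c(w;u)\in\mathbb N[q-1,a_1-1,\dots,a_r-1]$.

In [FRW] cells are indexed by codimension. We index them by dimension, and normalize the overall sign in (III) by $c(e;e)=1$.

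**Previous results.** The conjectures rest on computer calculations. The specializations $y=0$ and $y=-1$ and the top coefficient in $y$ are determined in [AMSS3].

The cohomological limit of (III) is the conjecture of Aluffi and Mihalcea [AM] that equivariant Chern–Schwartz–MacPherson (CSM) classes of Schubert cells are Schubert positive. Huh [Hu] proved CSM positivity for Grassmannians, and his proof is equivariant. For general $G/P$, non-equivariant nonnegativity was proved in [AMSS1]. To my knowledge (I), (II) and (III) were all open.

**New results.**

**Theorem A.** *For every $G/P$ and all $u,w\in W^P$,*
$$(-1)^{\ell(u)}c^P(w;u)\in\mathbb N[q-1,\ a_1-1,\dots,a_r-1].$$

**Theorem B.** *Conjecture (I) is false.*

1. *In $S_{10}$ let $w=[4,6,8,9,10,1,2,3,5,7]$ and $u=[1,3,5,2,7,4,9,6,8,10]$. The monomial $y^7a_1^0\cdots a_9^0$ has coefficient $-336$ in $C(w;u)$.*
2. *There are $N$ and $u'\le w'$ in $S_N$ such that $\overline C(w';u')$ is negative at $y=1$.*

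**Theorem C.** *Conjecture (II) is false. There are $N$ and $u'\le w'$ in $S_N$ such that $\overline C(w';u')$ has three consecutive positive coefficients with $b_j^2<b_{j-1}b_{j+1}$.*

The proofs of B(2) and C are asymptotic, and I do not give an explicit $N$. The proof of Theorem A also gives the strict and the equivariant CSM conjectures of [AM], in a stronger form.

**Corollary D.** *For $u\le w$ in $W^P$, the coefficient of $[X_P(u)]_T$ in $c^T_{SM}(X_P(w)^\circ)$ is a nonempty sum of products $\prod_{\alpha\in J}(1+\alpha)$, where each $J$ is a set of $\ell(u)$ positive roots.*

**Method and credits.** We start from the idea of [AM]: compute with logarithmic forms on a Bott–Samelson variety, where each $\mathbb P^1$-bundle contributes one Demazure–Lusztig operator.

A conjugation identity for these operators, a form of the duality in [AMSS1, AMSS2], turns $c^P(w;u)$ into the numerator of a Hilbert series. A vanishing theorem of Davis and Vilonen [DV] shows that this series belongs to an actual module. Our use of products of projective spaces follows [AGM].

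The same operators degenerate to the recursion for Kazhdan–Lusztig $R$-polynomials, as in [BN]. Boe [Bo] showed that $R$-polynomials need not alternate in sign. Our example was suggested by the cluster varieties of star-shaped quivers [LS].

## 2. Bott–Samelson calculus

Let $X=G/B$, with fixed points $e_v$ for $v\in W$. The line bundle $\mathcal L_\lambda=G\times^B\mathbb C_\lambda$ has weight $v\lambda$ at $e_v$. Thus $[T_X]=\sum_{\alpha>0}[\mathcal L_{-\alpha}]$, the bundle $A=\mathcal L_{-\rho}$ is ample, and $\omega_X=A^{-2}$.

Following [KK], identify localized $K_T(X)$ with the twisted group algebra of $W$. It has basis $\delta_v=[\mathcal O_{e_v}]$ and relations $\delta_v\delta_{v'}=\delta_{vv'}$ and $\delta_vf=v(f)\delta_v$. Tensoring with $\mathcal L_\lambda$ is right multiplication by $e^\lambda$.

Write $\delta_i=\delta_{s_i}$, let $\xi$ be a variable, and define $\partial_i,\mathcal T_i,\mathcal Q_i$ by
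$$\delta_i=a_i+(1-a_i)\partial_i,\qquad
\mathcal T_i=-\frac{1+y}{1-a_i}+\frac{1+ya_i}{1-a_i}\,\delta_i,\qquad
\mathcal Q_i=\frac{1-\xi}{1-a_i^{-1}}+\frac{1-\xi a_i}{1-a_i}\,\delta_i .$$
For a reduced word $w=s_{i_1}\cdots s_{i_\ell}$, let $\partial_w,\mathcal T_w,\mathcal Q_w$ be the corresponding products. Then $\partial_i^2=\partial_i$, and by [KK] and [AMSS2, Theorem 1.1],
$$[\mathcal O_{X(w)}]=\partial_w,\qquad MC_y(X(w)^\circ)=\mathcal T_w=\sum_u c(w;u)\,\partial_u. \tag{1}$$

Let $\theta:Z\to X(w)\subset X$ be the Bott–Samelson resolution, with boundary $D=D_1+\dots+D_\ell$. Write $\Omega^p_{\log}=\Omega^p_Z(\log D)$, and put
$$\mathcal P_w=\sum_p(-\xi)^p\,\theta_*[\Omega_{\log}^{\ell-p}],\qquad \kappa=e^\rho\prod_{\alpha>0}(1-\xi e^{-\alpha}).$$

**Lemma 2.1.** *We have*
$$\mathcal T_w=\sum_py^p\,\theta_*[\Omega^p_{\log}(-D)],\qquad \mathcal Q_w=\sum_p(-\xi)^p\,\theta_*[\Omega^p_{\log}],\qquad \kappa\,\mathcal P_w\,\kappa^{-1}=\mathcal Q_w.$$

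*Proof.* The fixed points of $Z$ are the *walks* $e=v_0,v_1,\dots,v_\ell$ with $v_j\in\{v_{j-1},v_{j-1}s_{i_j}\}$. Put $\gamma_j=v_{j-1}\alpha_{i_j}$.

If $v_j=v_{j-1}$, the point lies on $D_j$. The $j$-th cotangent weight and the weight of $\mathcal O(-D_j)$ are then $\gamma_j$, and the $j$-th weight of $\Omega^1_{\log}$ is $0$. Otherwise the point is not on $D_j$, and the $j$-th weights of $\Omega_Z^1$ and $\Omega^1_{\log}$ are both $-\gamma_j$. Localization gives the first two formulas.

Consequently $\mathcal P_w=(-\xi)^\ell\mathcal Q_w(\xi^{-1})$ is the product, along the word, of the elements
$$\frac{1-\xi}{1-a_i^{-1}}+\frac{a_i-\xi}{1-a_i}\,\delta_i .$$
Since $\kappa/s_i(\kappa)=(1-\xi a_i)/(a_i-\xi)$, conjugation by $\kappa$ sends this element to $\mathcal Q_i$. ∎

## 3. Proof of Theorem A

### 3.1. An algebraic lemma

**Lemma 3.1.** *Let $S$ be a $\mathbb Z^m$-graded polynomial ring over $\mathbb C$ whose variables have nonzero degrees in $\mathbb N^m$. Let $M$ be a finitely generated graded module. Suppose that its minimal free resolution $F_\bullet$ has only summands $S(e)$ with $e\in\mathbb N^m$. Then its K-polynomial*
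$$K(M)=\sum_i(-1)^i\sum_{S(e)\text{ in }F_i}x^{-e}$$
*lies in $\mathbb N[x_1^{-1}-1,\dots,x_m^{-1}-1]$.*

*Proof.* Fix $k\in\mathbb N^m$ and put $\mathbb P=\prod_j\mathbb P^{k_j}$. For $e\in\mathbb N^m$, the bundle $\mathcal O(e-k)$ has no higher cohomology. Its Euler characteristic is $\prod_j\binom{e_j}{k_j}$, which is the coefficient of $\prod_j(x_j^{-1}-1)^{k_j}$ in $x^{-e}$.

Substitute a section of $\mathcal O(d)$ for each variable of degree $d$. This turns $F_\bullet$ into a complex $\widetilde F_\bullet$ on $\mathbb P$, with $\mathcal O(e)$ in place of $S(e)$.

Let $\Sigma$ be the vector space of all such substitutions. Each $\mathcal O(d)$ is globally generated, so in local trivializations the evaluation map from $\Sigma\times\mathbb P$ to $\operatorname{Spec}S$ is smooth. Hence the universal complex resolves its cokernel. By generic flatness over $\Sigma$, a general $\widetilde F_\bullet$ resolves a sheaf $\mathcal C$.

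The sheaf $\mathcal C(-k)$ has a finite left resolution by sheaves without higher cohomology, so it has no higher cohomology. The desired coefficient of $K(M)$ is therefore $\chi(\mathcal C(-k))=h^0(\mathcal C(-k))\ge0$. ∎

### 3.2. Input from Hodge theory

We use left $\mathcal D$-modules and the following three results.

**(H1) Direct images** [Sa1, §2.3; Sa2]. Let $V\subset X$ be smooth and locally closed of dimension $n$, with affine inclusion $j$. Let $\varphi:\widetilde V\to X$ extend $j$, where $\widetilde V$ is smooth and projective and $E=\widetilde V\smallsetminus V$ is a simple normal crossing divisor. The $\mathcal D$-module direct image $\mathcal M_V=j_+\mathcal O_V$ underlies a mixed Hodge module.

Index its Hodge filtration to start at $F_0$, and put $\mathcal G=\operatorname{gr}^F\mathcal M_V$. This is a coherent module over $\operatorname{Sym}T_X$. Its Koszul complexes
$$\mathcal K_p(\mathcal G)=[\,\cdots\to\mathcal G_{p-2}\otimes\Lambda^2T_X\to\mathcal G_{p-1}\otimes T_X\to\mathcal G_p\,],$$
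ending in degree $0$, satisfy
$$\omega_X\otimes \mathcal K_p(\mathcal G)\simeq R\varphi_*\Omega^{n-p}_{\widetilde V}(\log E)[p].$$
The filtration and this isomorphism are canonical, hence equivariant for a group acting on the data.

**(H2) Non-characteristic restriction** ([Sa2, Lemma 2.25], applied to the diagonal). Let $\mathcal M,\mathcal N$ be mixed Hodge modules whose characteristic varieties meet only in the zero section. Then $\mathcal M\otimes_{\mathcal O}\mathcal N$, with the tensor product filtration, underlies a mixed Hodge module. Moreover $\operatorname{gr}\mathcal M$ and $\operatorname{gr}\mathcal N$ are Tor-independent over $\mathcal O_X$, and
$$\operatorname{gr}(\mathcal M\otimes\mathcal N)=\operatorname{gr}\mathcal M\otimes_{\mathcal O}\operatorname{gr}\mathcal N.$$

**(H3) Vanishing** [DV, Theorem 1.3]. For every mixed Hodge module $\mathcal M$ on $X=G/B$,
$$H^i(X,F_p\mathcal M\otimes A^{-1})=0\qquad\text{for all }p\text{ and all }i>0.$$
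This is the case $\lambda=0$ of their theorem, in which untwisted modules correspond to $\lambda=\rho$. By the long exact sequence, the same vanishing holds for $\operatorname{gr}_p\mathcal M$.

### 3.3. A module whose K-polynomial is the coefficient

Fix $u,w\in W^P$, put $\ell=\ell(w)$, and let $\pi:X\to G/P$ be the projection. Let $Y=\overline{B^-uP/P}$ and $V=\pi^{-1}(B^-uP/P)$. Pull back a Bott–Samelson resolution of $Y$ along $\pi$. This gives a $B^-$-equivariant map $\varphi:\widetilde V\to X$ with boundary $E$, as in (H1).

We have $\varphi_*[\mathcal O(-E)]=\pi^*[\mathcal O_Y(-\partial Y)]$. The classes $[\mathcal O_Y(-\partial Y)]$, as $u$ varies, form the basis dual to the Schubert structure sheaves [Br, GK]. Also $\pi_*MC_y(X(w)^\circ)=MC_y(X_P(w)^\circ)$.

At points over $x\in X$, the images of $d\theta$ and $d\varphi$ contain $\mathfrak b\cdot x$ and $\mathfrak b^-\cdot x$ respectively. So the two maps are transverse, and $\Gamma=Z\times_X\widetilde V$ is empty or smooth of dimension $\ell-\ell(u)$. Omitting pullback symbols, Lemma 2.1 gives
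$$c^P(w;u)=\sum_py^p\,\chi\big(\Gamma,\Omega^p_{\log}(-D-E)\big).$$

Put
$$\mathcal G=\operatorname{gr}\mathcal M_{X(w)^\circ},\qquad \mathcal F=\operatorname{gr}_0\mathcal M_V\simeq R\varphi_*\omega_{\widetilde V/X}(E),\qquad \xi=q^{-1}.$$
Let $\vee$ invert the characters of $T$ and fix $q$. Since $\omega_\Gamma=\omega_Z\otimes\omega_{\widetilde V/X}$, Serre duality gives
$$(-1)^{\ell(u)}c^P(w;u)^\vee=\xi^{-\ell}\,\chi(X,\mathcal Q_w\otimes\mathcal F). \tag{2}$$

Define
$$M=\bigoplus_{p\ge0}H^0(X,\mathcal G_p\otimes\mathcal F\otimes A^{-1}).$$
Through the surjection $\mathfrak g\otimes\mathcal O_X\to T_X$ and the action on $\mathcal G$, this is a finitely generated, graded, $T$-equivariant $\operatorname{Sym}\mathfrak g$-module.

The $\mathcal D$-module $\mathcal M_{X(w)^\circ}$ is $B$-equivariant, and its Hodge filtration is $B$-stable. So the vector fields from $\mathfrak b$ preserve each $F_p$ and act as zero on $\mathcal G$. Thus $M$ is a module over $S=\operatorname{Sym}(\mathfrak g/\mathfrak b)$. If $\xi$ records the degree, the variables of $S$ have characters $\xi e^{-\alpha}$ for $\alpha>0$.

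The characteristic varieties of $\mathcal M_{X(w)^\circ}$ and $\mathcal M_V$ annihilate $\mathfrak b$ and $\mathfrak b^-$ respectively, so (H2) applies. It shows that $\mathcal G_p\otimes\mathcal F$ is a *direct summand* of $\operatorname{gr}_p(\mathcal M_{X(w)^\circ}\otimes\mathcal M_V)$. By (H3),
$$H^i(X,\mathcal G_p\otimes\mathcal F\otimes A^{-1})=0\qquad(i>0). \tag{3}$$

By (H1),
$$\sum_p\xi^p[\mathcal G_p\otimes A^{-1}]=\frac{\mathcal P_w\otimes A}{\sum_j(-\xi)^j[\Lambda^jT_X]}=\mathcal P_w\,\kappa^{-1}.$$
By Lemma 2.1 this equals $\kappa^{-1}\mathcal Q_w$. Tor-independence and (3) now give $\kappa\operatorname{ch}M=\chi(X,\mathcal Q_w\otimes\mathcal F)$. Since $\kappa\operatorname{ch}M=e^\rho K(M)$, equation (2) becomes
$$(-1)^{\ell(u)}c^P(w;u)^\vee=\xi^{-\ell}e^\rho K(M). \tag{4}$$

### 3.4. Bounding the syzygies

Let $Q^+=\sum_i\mathbb N\alpha_i$.

**Lemma 3.2.** *Every character $\xi^pe^\mu$ of $\operatorname{Tor}^S_*(M,\mathbb C)$ satisfies $p\le\ell$ and $\mu+\rho\in Q^+$.*

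*Proof.* Since $\mathfrak b$ acts as zero, the Koszul complex $M\otimes\Lambda^\bullet\mathfrak g$ has homology $\operatorname{Tor}^S_*(M,\mathbb C)\otimes\Lambda^\bullet\mathfrak b$. By (3), this is the hypercohomology of $\mathcal G\otimes\mathcal F\otimes A^{-1}\otimes\Lambda^\bullet\mathfrak g$.

Filter the latter complex using
$$0\to\mathfrak b_X\to\mathfrak g\otimes\mathcal O_X\to T_X\to0,\qquad \mathfrak b_X=G\times^B\mathfrak b.$$
In internal degree $p$, the graded pieces are shifts of $\mathcal K_{p-j}(\mathcal G)\otimes\mathcal F\otimes A^{-1}\otimes\Lambda^j\mathfrak b_X$. By (H1), Tor-independence and transversality, their hypercohomology groups are
$$H^*\big(\Gamma,\ \Omega_{\log}^{\ell-p+j}\otimes\omega_{\widetilde V/X}(E)\otimes A\otimes\Lambda^j\mathfrak b_X\big). \tag{5}$$
These vanish for $p>\ell+\dim\mathfrak b$. Because $\Lambda^\bullet\mathfrak b$ has top degree $\dim\mathfrak b$, the degree bound follows. It remains to show that all weights of (5) lie in $-\rho+Q^+$.

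For a $T$-module $U$ whose weights are roots, let $\Sigma^+U$ and $\Sigma^-U$ be the sums of its positive and its negative weights. All tangent weights at fixed points of $Z$, $\widetilde V$ and $\Gamma$ are roots.

We claim that, for an equivariant vector bundle $\mathcal E$ on $\Gamma$, each weight of $H^*(\Gamma,\mathcal E)$ lies in
$$\nu+\Sigma^+T_\gamma\Gamma+Q^+ \tag{6}$$
for some fixed point $\gamma$ and some weight $\nu$ of $\mathcal E_\gamma$. To see this, filter $\Gamma$ by the Białynicki-Birula cells $\Gamma_\gamma$ whose tangent weights at $\gamma$ are negative. The local cohomology of $\mathcal E$ along $\Gamma_\gamma$ is filtered by the spaces
$$H^0(\Gamma_\gamma,\mathcal E\otimes\det \mathcal N\otimes\operatorname{Sym}^k\mathcal N),$$
where $\mathcal N$ is the normal bundle. Functions on the cell have weights in $Q^+$, and $\mathcal N_\gamma$ is the positive part of $T_\gamma\Gamma$. This proves the claim.

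Apply (6) to (5) at a fixed point lying over $e_v$. Taking all tangent spaces at the images of this point, we have
$$\Sigma^+T\Gamma=\Sigma^+TZ+\Sigma^+T\widetilde V-\Sigma^+TX.$$
We split $\nu+\Sigma^+T\Gamma$ into three parts.

- The nonzero weights of $\Omega^1_{\log}$ form a sub-multiset of the cotangent weights of $Z$. So any weight of $\Omega^\bullet_{\log}$, plus $\Sigma^+TZ$, lies in $Q^+$.
- Let $O$ be the stratum of $(\widetilde V,E)$ through our point. The weight of $\omega_{\widetilde V/X}(E)$, plus $\Sigma^+T\widetilde V-\Sigma^+TX$, equals
$$(\Sigma^+T\widetilde V-\Sigma^+TO)+(\Sigma^-TX-\Sigma^-TO).$$
The first bracket is in $Q^+$ because $TO\subset T\widetilde V$. The second is in $Q^+$ because $O$ is $B^-$-stable, so the image of $TO$ contains $\mathfrak b^-\cdot e_v$, which is the negative part of $TX$.
- The weights of $A\otimes\Lambda^j\mathfrak b_X$ have the form $\frac12\sum_{\alpha>0}\pm\alpha$. They lie in $-\rho+Q^+$.

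Adding the three parts proves the lemma. ∎

**Proof of Theorem A.** Grade $S$ by $\mathbb Z^{r+1}$ using the characters $\xi,a_1,\dots,a_r$. By Lemma 3.2, the twist of $M$ by $\xi^{-\ell}e^\rho$ satisfies the hypothesis of Lemma 3.1. So (4) lies in $\mathbb N[q-1,e^{\alpha_1}-1,\dots,e^{\alpha_r}-1]$. Apply $\vee$. ∎

**Proof of Corollary D.** Put $q=e^{-\hbar}$, and expand $c^P(w;u)$ as a power series in $\hbar$ and the roots. By [AMSS3], it has no terms of degree below $\ell(u)$, and its part of degree $\ell(u)$ is the CSM coefficient homogenized by $\hbar$.

Pass from $M$ to an initial module, and filter that by shifted coordinate rings of coordinate subspaces. Then (4) gives a finite sum
$$c^P(w;u)=(-1)^{\ell(u)}\sum_J m_J\prod_{\alpha\in J}(1-e^{\hbar+\alpha}).$$
Here the $J$ are sets of positive roots, possibly repeated, and the $m_J$ are characters. The leading terms with $|J|$ minimal cannot cancel. Hence all $|J|\ge\ell(u)$, and the homogenized CSM coefficient is $\sum_{|J|=\ell(u)}\prod_{\alpha\in J}(\hbar+\alpha)$.

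At $\hbar=0$ we have $\mathcal T_w=\delta_w$. The sum then becomes the coefficient of $[X_P(u)]_T$ in the class of the fixed point $w$. That coefficient is $[Y]_T|_w$, which is nonzero for $u\le w$. So the sum is nonempty. ∎

## 4. The equivariant counterexample

### 4.1. $R$-polynomials as constant terms

Let $R_{u,w}(q)$ be the Kazhdan–Lusztig $R$-polynomial. It counts the $\mathbb F_q$-points of $BwB/B\cap B^-uB/B$ [KL, De].

**Proposition 4.1.**

1. *$c(w;u)$ is a $\mathbb Z[y]$-combination of characters $e^{-\beta}$, with $\beta$ in the root lattice and in the zonotope $\sum_{\alpha>0}[0,\alpha]$.*
2. *Setting all $a_i=0$ in $c(w;u)$ gives $R_{u,w}(q)$.*
3. *If $s_ku>u$, setting $a_i=0$ for all $i\ne k$ gives $R_{u,w}(q)+q\,a_kR_{s_ku,w}(q)$.*

*Proof.* Write $\mathcal T_w=\sum_vm_{w,v}\delta_v$. Then $m_{w,v}$ is a sum, over the walks ending at $v$, of products of factors
$$-\frac{1+y}{1-e^{-\gamma_j}}\quad\text{if }v_j=v_{j-1},\qquad\qquad\frac{1+ye^{-\gamma_j}}{1-e^{-\gamma_j}}\quad\text{otherwise}. \tag{7}$$
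For a reduced word $v=s_{j_1}\cdots s_{j_l}$, put $\beta_t=s_{j_1}\cdots s_{j_{t-1}}\alpha_{j_t}$. These are distinct positive roots. Induction on $l$ gives
$$\delta_v=\sum_{J\subset\{1,\dots,l\}}\ \prod_{t\in J}(1-e^{-\beta_t})\prod_{t\notin J}e^{-\beta_t}\prod_{t\in J}\partial_{j_t}. \tag{8}$$
Substituting (8) into $\mathcal T_w$ computes $c(w;u)$.

(1) The factors (7) have finite limits along every regular one-parameter subgroup. The exponents in (8) lie in the negative of the zonotope. So the Newton polytope of $c(w;u)$ lies there too. All these expressions involve only the $a_i$, so the exponents are in the root lattice.

(2) At $a_1=\dots=a_r=0$, the two factors (7) become $(q-1,\,1)$ if $\gamma_j>0$ and $(0,\,q)$ if $\gamma_j<0$. So for $ws>w$ the specialized coefficients satisfy
$$m_{ws,v}=\begin{cases}m_{w,vs}&vs<v,\\ (q-1)m_{w,v}+q\,m_{w,vs}&vs>v.\end{cases}$$
This is the defining recursion of the $R$-polynomials. Also, (8) specializes to $\partial_v$.

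(3) Write $s=s_k$ and $a=a_k$, and set the other $a_i$ to zero. Each $m_{w,v}$ becomes a rational function of $a$ that is finite at infinity and has no pole except possibly at $a=1$. The expression (8) becomes $\partial_v$ if $sv>v$. If $sv<v$, choosing a word that begins with $s$ gives $(1-a)\partial_v+a\partial_{sv}$. Hence
$$c(w;u)=m_{w,u}+a\,m_{w,su},\qquad c(w;su)=(1-a)\,m_{w,su}.$$
By (1), both have degree at most one in $a$.

Every walk from $e$ to $su$ crosses the wall of $\alpha_k$ from its positive side. At that step $\gamma_j=\alpha_k$, so $m_{w,su}$ vanishes at $a=-1/y$. Together with (2), this gives $c(w;su)=(1+ya)R_{su,w}$. Letting $a\to\infty$ in the formula for $c(w;u)$ shows that its linear coefficient is $-yR_{su,w}$. ∎

### 4.2. Five lines in $\mathbb P^4$

**Proposition 4.2.** *For $u,w\in S_{10}$ as in Theorem B(1),*
$$R_{u,w}=(q-1)^5(q^2-q+1)^5+q(q-1)^{13},$$
$$R_{s_9u,w}=(q-1)^6(q^2-q+1)^4+q(q-1)^{12}.$$

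*Proof.* Consider a $5\times10$ matrix of rank $5$, with columns $\mathbf v_i$ indexed periodically by $\mathbb Z$. Put
$$f(i)=\min\{j\ge i:\mathbf v_i\in\langle\mathbf v_{i+1},\dots,\mathbf v_j\rangle\}.$$
Then $\mathbf v_i,\dots,\mathbf v_j$ have rank $\#\{l\in[i,j]:f(l)>j\}$.

Our $w$ has its only descent at position $5$, and $u<s_9u\le w$. By [KLS, §5], the open Richardson variety of $(u,w)$ projects isomorphically onto the locus in $\mathrm{Gr}(5,10)$ where
$$f(w(i))=u(i)+10\quad(i\le5),\qquad f(w(i))=u(i)\quad(i>5).$$
The same holds for $s_9u$. These maps are defined over $\mathbb Z$, so we may count points in large characteristic.

For $(u,w)$, the conditions say that $f(i)=i+3$ for odd $i$ and $f(i)=i+7$ for even $i$. For $i\in\mathbb Z/5$, let $\mathbf a_i,\mathbf b_i\in\mathbb P^4$ be the points given by $\mathbf v_{2i-1},\mathbf v_{2i}$. The rank formula gives:

- (a) The points $\mathbf a_i,\mathbf b_i$ span a line $\Lambda_i$. For $j\le4$, any $j$ cyclically consecutive lines span a $\mathbb P^j$.
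- (b) With $\mathbf p_i=\Lambda_{i-1}\cap\Lambda_i$, we have $\mathbf a_i\ne\mathbf p_i$ and $\mathbf b_i\ne\mathbf p_{i+1}$.

Conversely, (a) and (b) give these values of $f$. Indeed, each of the triples $\mathbf a_i,\mathbf b_i,\mathbf a_{i+1}$ and $\mathbf b_i,\mathbf a_{i+1},\mathbf b_{i+1}$ spans the plane $\Lambda_i+\Lambda_{i+1}$. Also, the hyperplane $\Lambda_{i+1}+\Lambda_{i+2}+\Lambda_{i+3}$ meets $\Lambda_i$ only in $\mathbf p_{i+1}$, and meets $\Lambda_{i+4}$ only in $\mathbf p_{i+4}$.

For $(s_9u,w)$ the only changes are $f(2)=10$ and $f(7)=9$. The same argument gives the same description, with $\mathbf a_5=\mathbf p_5$ in place of $\mathbf a_5\neq\mathbf p_5$.

We now classify the configurations of lines. Let $J=\{i:\mathbf p_i\ne\mathbf p_{i+1}\}$, and suppose that $J$ is nonempty and proper. The points $\mathbf p_i$ then span a vector space of dimension at most $|J|$. It contains each $\Lambda_i$ with $i\in J$ and meets the other lines. Omit one line whose index is not in $J$. The remaining four span a vector space of dimension at most $|J|+(4-|J|)=4$, contradicting (a).

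So there are exactly two $PGL_5$-orbits of line configurations.

| Configuration | Order of stabilizer | Choices of $(\mathbf a_i,\mathbf b_i)$ on one line | Choices when $\mathbf a_5=\mathbf p_5$ |
|---|---|---|---|
| Pentagon with independent vertices | $(q-1)^4$ | $q^2-q+1$ | $q-1$ |
| Five general lines through a point | $q^4(q-1)$ | $q(q-1)$ | $q$ |

Each configuration of ten points lifts to $(q-1)^{10}$ matrices, and $GL_5$ acts freely on matrices of rank $5$. Therefore
$$R_{u,w}=(q-1)^9\left(\frac{(q^2-q+1)^5}{(q-1)^4}+\frac{q^5(q-1)^5}{q^4(q-1)}\right).$$
Using the last column of the table for the fifth line gives $R_{s_9u,w}$. ∎

**Proof of Theorem B(1).** Here $\ell(w)-\ell(u)=22-7=15$. By Propositions 4.1 and 4.2,
$$C(w;u)\big|_{a_1=\dots=a_9=0}=(1+y)^5(1+y+y^2)^5-y(1+y)^{13}. \tag{9}$$
The coefficients of $y^2,\dots,y^7$ in $(1+y+y^2)^5$ are $15,30,45,51,45,30$. So the coefficient of $y^7$ in (9) is
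$$15+150+450+510+225+30-\binom{13}{6}=1380-1716=-336.\qquad∎$$

At $y=1$, the polynomial (9) takes the value $6^5-2^{13}=-416$.

## 5. Removing the torus

We show that non-equivariant coefficients in large flag varieties approximate values of equivariant coefficients in a fixed one. We work with $GL_N$, so $a_i=t_{i+1}/t_i$. The symbol $[\sigma^k]$ extracts a Taylor coefficient at $\sigma=0$.

Fix $u,w\in S_n$, and define
$$F(L_1,\dots,L_n,y)=C(w;u)\big|_{t_j=L_j}\cdot\frac{L_1\cdots L_n}{\prod_{i<j}(1+yL_j/L_i)}.$$
By Proposition 4.1(1), the exponent of $t_i$ in $C(w;u)$ is at least $-(n-i)$. So $F$ is a polynomial divided by $\prod_{i<j}(L_i+yL_j)$.

Choose integers $0=z_0<z_1<\dots<z_n=N$ and $0\le k_j<z_j-z_{j-1}$. Put $x_j=z_j-k_j$. Let $z,x\in S_N$ have first values $z_1,\dots,z_n$ and $x_1,\dots,x_n$ respectively, followed by the remaining values in increasing order.

**Lemma 5.1.** *Put $L_j=1+\sigma_j$. The function*
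$$g(L_n,y)=(1+yL_n)^{z_{n-1}}\,[\sigma_1^{k_1}\cdots\sigma_{n-1}^{k_{n-1}}]\ F\prod_{j<n}(1+yL_j)^{z_j-1} \tag{10}$$
*is a polynomial. With $m=z_n-z_{n-1}-1$ and $k=k_n$,*
$$\overline C(zw;xu)=[\sigma^k]\ g(1+\sigma,y)\,(1+y+y\sigma)^m. \tag{11}$$

We call the polynomials (10) *admissible*. They do not depend on $z_n$ or $k_n$. So for an admissible $g$, the right side of (11) is a non-equivariant Schubert coefficient for every $0\le k\le m$.

*Proof.* From the definitions, $\mathcal T_if=(\Psi_if)\partial_i+\Theta_if$, where
$$\Psi_if=(1+ya_i)s_if,\qquad\Theta_if=\frac{a_i(1+ya_i)s_if-(1+y)f}{1-a_i}.$$
Both operators preserve Laurent polynomials over $\mathbb Z[y]$. They are linear over $s_i$-invariants, and they extend to formal power series in the $t_b-1$.

*Step 1: a unique subword.* The element $z$ has the reduced word $\zeta_1\cdots\zeta_n$, where $\zeta_j=s_{z_j-1}\cdots s_{j+1}s_j$. Since $z$ is minimal in $zS_n$,
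$$\mathcal T_{zw}=\sum_{v\in S_n}\mathcal T_z\,c(w;v)\,\partial_v.$$
Expand this by choosing $\Psi$ or $\Theta$ at each letter. The letters given $\Psi$ form a subword. It can contribute to $\partial_{xu}$ only if its Demazure product lies in $xS_n$.

We claim that the only such subword omits exactly the first $k_j$ letters of each $\zeta_j$. Elements of $xS_n$ fix all $b>x_n$, so no $s_b$ with $b\ge x_n$ is used. The first $n-1$ blocks lie in $S_{z_{n-1}}$, so they leave the value $x_n$ in position $x_n$. To bring it to a position at most $n$, the last block must use all of $s_{x_n-1},\dots,s_n$. Each of these letters increases length. Removing them leaves the same problem with $n-1$ blocks, which proves the claim by induction.

Thus
$$c(zw;xu)=\Xi_1\cdots\Xi_n\,c(w;u),\qquad \Xi_j=\Theta_{z_j-1}\cdots\Theta_{x_j}\Psi_{x_j-1}\cdots\Psi_j.$$

*Step 2: a string of $\Theta$'s.* Suppose $f$ does not involve $t_{b+1},\dots,t_{b+k}$. Then $\Theta_{b+k-1}\cdots\Theta_bf$ is the coefficient of $\partial_e$ in $\mathcal T_{b+k-1}\cdots\mathcal T_bf$. By (1), this is the coefficient of the point class in $MC_y(\mathbb A^k)\cdot f|_{t_b=L}$ on $\mathbb P^k$, where $L=[\mathcal O(-1)]$.

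Now set $t_b=\dots=t_{b+k}=1$. The logarithmic cotangent bundle of $\mathbb P^k$ along a hyperplane is $\mathcal O(-1)^{\oplus k}$, so $MC_y(\mathbb A^k)=L(1+yL)^k$. The Schubert classes are the powers of $1-L$. So the coefficient is
$$(-1)^k[\sigma^k]\ L(1+yL)^kf|_{t_b=L},\qquad L=1+\sigma.$$

*Step 3: induction.* For $f=f(t_1,\dots,t_n)$ we have
$$\Psi_{x_n-1}\cdots\Psi_nf=f(t_1,\dots,t_{n-1},t_{x_n})\prod_{b=n}^{x_n-1}(1+yt_{x_n}/t_b).$$
The operators $\Xi_1,\dots,\Xi_{n-1}$ involve only $t_1,\dots,t_{z_{n-1}}$. So we may set the other variables to $1$ after applying $\Xi_n$. By Step 2, $\Xi_nf$ becomes
$$(-1)^{k_n}[\sigma_n^{k_n}]\ (1+yL_n)^m\cdot L_n\,f(t_1,\dots,t_{n-1},L_n)\prod_{b=n}^{z_{n-1}}(1+yL_n/t_b). \tag{12}$$

Write the last product as $\prod_{b\le z_{n-1}}(1+yL_n/t_b)$ divided by $\prod_{b<n}(1+yL_n/t_b)$. The numerator is symmetric. It commutes with the remaining operators and specializes to $(1+yL_n)^{z_{n-1}}$. Induction on $n$, in power series over $\mathbb Q(y)$, gives (10) and (11).

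Finally, take $f=c(w;u)$. Up to sign, $g$ is obtained by applying $\Xi_1\cdots\Xi_{n-1}$ to the expression after the dot in (12) and setting all $t_b=1$. Since $c(w;u)$ has no negative powers of $t_n$, the result is a polynomial. ∎

From now on $v$ is a complex variable. Put
$$\eta=\frac y{1+y},\qquad L(v)=1+\frac{v}{\eta(1-v)}.$$

**Lemma 5.2.** *Fix $r_1,\dots,r_n\in[0,1)$ and $y_0\ge\frac12$. On a complex neighborhood of $(y,v)=(y_0,r_n)$, the function*
$$F\big(L(r_1),\dots,L(r_{n-1}),L(v),y\big)$$
*is a uniform limit of functions $g(L(v),y)/\Pi$. Here $g$ is admissible, and $\Pi$ is holomorphic, nowhere zero, and positive at real points.*

*Proof.* For $h$ holomorphic near $L=1$, put
$$\mathsf E_{m,k}h=\frac{[\sigma^k]\,h(1+\sigma)(1+y+y\sigma)^m}{\binom mk\,y^k(1+y)^{m-k}}.$$
Write the numerator as a residue and substitute $1+\sigma=L(v)$. It becomes
$$y^k(1+y)^{m-k}\,[v^k]\ h(L(v))\,(1-v)^{-(m-k)-1}.$$
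So if $h(L(v))=\sum_ih_iv^i$, then
$$\mathsf E_{m,k}h=\sum_{i\le k}h_i\,\frac{k(k-1)\cdots(k-i+1)}{m(m-1)\cdots(m-i+1)}.$$
For $k=\lfloor rm\rfloor$, the fraction is at most $r^i$ and tends to $r^i$ as $m\to\infty$. Hence $\mathsf E_{m,k}h\to h(L(r))$ whenever $h(L(v))$ is holomorphic near the disc $|v|\le r$. By Cauchy's estimates, the convergence is uniform in compact families.

Now put $L_j=L(v_j)$. We have
$$L_i+yL_j=\frac{(1+y)\big(y+v_i(1-y-v_j)\big)}{y(1-v_i)(1-v_j)}.$$
For $y=y_0$ and $|v_i|,|v_j|<1$, this is nonzero if $v_i=0$. It is also nonzero if $v_j\in[0,1)$, because then $|1-y_0-v_j|\le y_0$.

Fix $r'$ with $\max_jr_j<r'<1$. By compactness, there is a closed neighborhood of $(y_0,r_n)$ with the following property. For $(y,v)$ in it and each $j<n$, the function $F$ is regular at
$$(v_1,\dots,v_n)=(0,\dots,0,v_j,r_{j+1},\dots,r_{n-1},v),\qquad |v_j|\le r'.$$

Take $k_j=\lfloor r_j(z_j-1)\rfloor$. Up to a factor $\Pi$ of the stated kind, (10) is obtained from $F$ by applying $\mathsf E_{z_j-1,k_j}$ in the $j$-th variable for each $j<n$. Each such operator is a finite combination of derivatives at $v_j=0$.

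Let $z_{n-1}\to\infty$, then $z_{n-2}\to\infty$, and so on. The one-variable limit applies at each stage. The constraint $k_j<z_j-z_{j-1}$ holds once $z_j$ is large compared with $z_{j-1}$. The iterated limit is the required function. ∎

**Proof of Theorem B(2).** Take $u,w\in S_{10}$ as above, $y=1$, and $L_j=K^{10-j}$ with $K$ large. Then every $a_i=1/K$, so $F<0$ by (9). These $L_j$ equal $L(r_j)$ for some $r_j\in[0,1)$, with $r_{10}=0$. By Lemma 5.2, some admissible $g$ has $g(1,1)<0$. Apply (11) with $m=k=0$. ∎

## 6. Failure of log-concavity

Say that a real-analytic function $H(\eta,v)$ has a *fold* at a point if, at that point,
$$H=H_\eta=0,\qquad H_{\eta\eta}>0,\qquad H_v\neq0.$$
By the implicit function theorem, a fold persists under $C^2$-small perturbations. For a fold at $(\eta_0,v_0)\in(0,1)^2$, define its *width* to be
$$\lambda=\frac{\eta_0(1-\eta_0)\,H_{\eta\eta}}{(1-v_0)\,|H_v|}.$$
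Multiplying $H$ by a positive function preserves the fold and its width.

**Lemma 6.1.** *Let $g\in\mathbb R[L,y]$. Suppose that $H(\eta,v)=g(L(v),y)$ has a fold of width $\lambda$ at $(\eta_0,v_0)\in(0,1)^2$. Suppose also that $\mathbb Z+\mathbb Zv_0$ meets every open interval of length $\lambda$. Then for some $0\le k\le m$, the polynomial*
$$\sum_jb_jy^j=[\sigma^k]\,g(1+\sigma,y)(1+y+y\sigma)^m$$
*has three consecutive positive coefficients with $b_j^2<b_{j-1}b_{j+1}$.*

*Proof.* Write $g(1+\sigma,y)=\sum g_{ab}\sigma^ay^b$. Put
$$M_j=\frac{m!}{(m-j)!\,(j-k)!\,k!},\qquad \eta_j=\frac{j-k}{m-k}.$$
For $m$ large and $(\eta_j,k/m)$ near $(\eta_0,v_0)$, the multinomial theorem gives
$$h_j:=\frac{b_j}{M_j}=\sum_{a,b}g_{ab}\,\frac{(m-j)!}{(m-j+b)!}\,\frac{(j-k)!}{(j-k+a-b)!}\,\frac{k!}{(k-a)!}.$$
In each term, the numerator and denominator have equally many linear factors after cancellation. So $h_j=h(\eta_j,k/m,1/m)$ for a rational function $h(\eta,v,\varepsilon)$ that is regular near $(\eta_0,v_0,0)$.

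At $\eta=\eta_j$ and $v=k/m$ we have $(j-k)/(m-j)=y$ and $k/(j-k)=L(v)-1$. Hence $h(\eta,v,0)=H(\eta,v)$.

For $(v,\varepsilon)$ near $(v_0,0)$, the function $h(\cdot,v,\varepsilon)$ has a unique local minimum near $\eta_0$. Its value is
$$H_v\,(v-v_0)+h_\varepsilon\,\varepsilon+O\big((v-v_0)^2+\varepsilon^2\big),$$
with derivatives evaluated at the fold.

By hypothesis there is $\vartheta\in\mathbb Z+\mathbb Zv_0$ such that $\mu=H_v\vartheta+h_\varepsilon$ satisfies
$$0<\mu<\frac{\eta_0(1-\eta_0)H_{\eta\eta}}{1-v_0}. \tag{13}$$
Choose integers $m\to\infty$ and $k$ with $k-v_0m\to\vartheta$. This is possible by periodicity if $v_0$ is rational, and by Kronecker's theorem otherwise.

Choose $j$ with $\eta_j$ nearest to the minimum point. Then $mh_j\to\mu$, and $h_\eta=O(1/m)$ at $\eta_j$. Taylor's formula gives
$$h_{j\pm1}-h_j=O(m^{-2}),\qquad h_{j-1}+h_{j+1}-2h_j=\frac{H_{\eta\eta}+o(1)}{(1-v_0)^2m^2}.$$
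So $h_{j-1},h_j,h_{j+1}$ are positive for large $m$, and
$$\frac{h_{j-1}h_{j+1}}{h_j^2}=1+\frac{H_{\eta\eta}+o(1)}{(1-v_0)^2\mu\,m}.$$
On the other hand,
$$\frac{M_{j-1}M_{j+1}}{M_j^2}=\frac{(m-j)(j-k)}{(m-j+1)(j-k+1)}=1-\frac{1+o(1)}{(1-v_0)\,\eta_0(1-\eta_0)\,m}.$$
By (13), the product of these two ratios exceeds $1$ for large $m$. ∎

**Proof of Theorem C.** We use the same $u,w\in S_{10}$.

*Step 1: a fold of the equivariant coefficient.* Set $a_1=\dots=a_8=0$ and $a_9=\tau$, and write $\eta=\frac12+t$. By Propositions 4.1(3) and 4.2,
$$\frac{C(w;u)}{(1+y)^{15}}=p_5(t)+\tau\,\eta\,p_4(t),\qquad p_l(t)=\left(\tfrac34+t^2\right)^l+t^2-\tfrac14. \tag{14}$$
Here $p_5=-\frac{13}{1024}+\frac{661}{256}t^2+\cdots$ and $p_4=\frac{17}{256}+\frac{43}{16}t^2+\cdots$. The omitted terms are even powers of $t$ with positive coefficients.

Work on the interval $|t|\le\frac1{10}$. The function $p_5$ is strictly convex, negative at $0$, and positive at both endpoints. The function $\eta p_4$ is positive. It is also convex, since $|p_4'|\le|t|\,p_4''$ gives
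$$(\eta p_4)''\ge(\eta-2|t|)\,p_4''>0.$$
So the minimum of (14) on this interval equals zero for a unique $\tau_0>0$, and it is attained at an interior point. This is a fold in the variables $(\eta,\tau)$. At the fold $\eta>\frac25$, so $y>\frac23$.

*Step 2: a fold with irrational second coordinate.* For large real $K$, define $r_1,\dots,r_9$ and the coordinate $v$ by
$$\frac{r_j}{1-r_j}=K^{10-j},\qquad\frac v{1-v}=K\tau.$$
Put $L_j=L(r_j)$ for $j\le9$ and $L_{10}=L(v)$. Then
$$a_j=\frac{\eta+K^{9-j}}{\eta+K^{10-j}}\quad(j\le8),\qquad a_9=\frac{\eta+K\tau}{\eta+K}.$$
These are analytic in $(\eta,\tau,1/K)$. At $1/K=0$ they equal $0$ and $\tau$ respectively.

Now $F$ is a positive multiple of $C(w;u)$. So for large $K$ it has a fold $(\eta_K,\tau_K)$ that depends continuously on $K$ and tends to the fold of Step 1. The corresponding coordinate $v_K=K\tau_K/(1+K\tau_K)$ is continuous, less than $1$, and tends to $1$. Fix a large $K$ for which $v_K$ is irrational.

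*Step 3: approximation.* Apply Lemma 5.2 at this fold. Uniform convergence of holomorphic functions implies convergence of their derivatives. So we obtain admissible polynomials $g_\nu$ such that $g_\nu(L(v),y)$ has a fold $(\eta_\nu,v_\nu)\to(\eta_K,v_K)$, with widths $\lambda_\nu$ tending to a positive limit.

Since $v_K$ is irrational, the denominators of the rational $v_\nu$, if there are infinitely many, tend to infinity. Hence for large $\nu$, the group $\mathbb Z+\mathbb Zv_\nu$ meets every open interval of length $\lambda_\nu$. Lemma 6.1 and (11) complete the proof. ∎
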